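\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\me}{\mathbb{E}}
\newcommand{\mmp}{\mathbb{P}}
\newcommand{\mn}{\mathbb{N}}
\newcommand{\mt}{\mathbb{T}}
\newcommand{\md}{\mathbb{D}}
\newcommand{\eee}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{On local large deviations for zeros of the Gaussian entire function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Z(t)$ be the number of zeros of the Gaussian entire function in a disk of area
$\pi t$. The analogous count for the Ginibre ensemble is a decoupled renewal process,
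hence a sum of independent indicators, and this gives access to fine asymptotics of
its large deviations. For $Z(t)$, only the leading term of the logarithm of these
probabilities has been known. We prove that the zeros decouple in the large deviation
regime. If $k=0$, or if $k/t$ tends to a positive limit other than $1$, then
$\mmp\{Z(t)=k\}$ is asymptotically equivalent to an explicit constant times the
probability that none of certain independent events occurs. In particular, we find
the hole probability up to a factor $1+o(1)$. Its logarithm contains terms of orders
$t^2$, $t\log t$, $t$, $\log^2 t$ and $\log t$, a constant and an oscillating term.
\end{abstract}

\section{Introduction}

Let $\xi_0,\xi_1,\ldots$ be independent standard complex Gaussian random variables.
The random series
$$F(z):=\sum_{n\geq0}\xi_n\frac{z^n}{\sqrt{n!}},\quad z\in\mathbb{C},$$
is called the {\it Gaussian entire function}. Its zeros form a point process of
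intensity $1/\pi$ whose law is invariant under the isometries of the plane, see
\cite{HKPV}. Denote by $Z(t)$ the number of zeros in the disk $\{|z|<\sqrt t\}$, so
that $\me[Z(t)]=t$. Our subject is the {\it local large deviations} of $Z(t)$, that
is, the behavior of $\mmp\{Z(t)=k\}$ as $t\to\infty$ and $k/t\to b\neq1$. For $k=0$
this is the {\it hole probability}.

The zero process is usually studied side by side with the infinite Ginibre process,
which has the same intensity and is built from the same kernel $\eee^{u\bar w}$. By
Kostlan's theorem \cite{Kostlan}, the squared moduli of the Ginibre points are
distributed as independent gamma variables with shape parameters $1,2,\ldots$ In the
terminology of \cite{AIK}, they form a decoupled standard random walk. Thus the
number $\hat N(t)$ of Ginibre points in $\{|z|<\sqrt t\}$ is a sum of independent
indicators. Using this, Forrester \cite{Forrester} obtained four terms of the
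expansion of $\log\mmp\{\hat N(t)=0\}$, and Charlier \cite{Charlier} reached the
constant term. Shirai \cite{Shirai} found the leading term of the local large
deviations. Buraczewski, Iksanov and Marynych \cite{BIM} treated general decoupled
random walks and proved in particular that, for $b>0$, $b\neq1$,
\begin{equation}\label{eq:ginibre}
-\log\mmp\{\hat N(t)=\lfloor bt\rfloor\}=\frac{|2b^2\log b-(b-1)(3b-1)|}{4}\,t^2
+\frac{|b-1|}{2}\,t\log t+O(t).
\end{equation}

No representation by independent indicators is known for $Z(t)$, and the results are
much coarser. Sodin and Tsirelson \cite{ST} showed that $-\log\mmp\{Z(t)=0\}$ is of
order $t^2$. The orders of other deviations were found in \cite{Krishnapur06,NSV}.
Nishry \cite{Nishry} proved that $-\log\mmp\{Z(t)=0\}\sim\eee^2t^2/4$. Ghosh and
Nishry \cite{GN} found the coefficient of $t^2$ for every $b$, with the error term
$O(t\log^2t)$, and Du \cite{Du} has recently obtained errors of the same kind for
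power-exponential weights. To the best of our knowledge, the second term has not
been determined for any $b$. Exact formulas are available for a different series,
$\sum_n\xi_nz^n$, whose zeros are determinantal \cite{PV}.

We have two goals. The first is to find $\mmp\{Z(t)=k\}$ up to a factor $1+o(1)$ for
every $b\neq1$. The answer is a product over independent events, multiplied by an
explicit constant. The second is to deduce the counterparts for $Z(t)$ of
\eqref{eq:ginibre} and of the expansion of Forrester and Charlier.

The proof has two parts. First, we dominate the joint density of the zeros of a
truncated series by a rotation-invariant determinantal density, to which Kostlan's
decoupling applies. This allows us to discard the coefficients whose variances are
very small. Second, we factorize the remaining polynomial into a part with zeros
inside the disk and a part with zeros outside, and evaluate the resulting integral
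asymptotically. Several ingredients come from earlier work. The joint density of
zeros was used for large deviations in \cite{ZZ,GN}. Weights given by the Mahler
measure appear in \cite{CV}. The main term $\sum_n\log^+(t^n/n!)$ for the hole
probability is Nishry's. The independence of the Schur parameters that we use, and
the Gaussian limit of the associated Blaschke product, are known from the theory of
truncated unitary matrices \cite{KK,Krishnapur09}.

\section{Main results}

\subsection{Local large deviations}

Put $\lambda_n=\lambda_n(t):=t^n/n!$. This is the variance of the $n$th term of $F$
on the circle $|z|=\sqrt t$. By Stirling's formula, $t^{-1}\log\lambda_n$ is close to
$\psi(n/t)$, where $\psi(x):=x(1-\log x)$ and $\psi(0):=0$.

For $b\in[0,\eee)$, $b\neq1$, let $b^\ast$ be the solution of $\psi(x)=\psi(b)$ in
$(0,\infty)$ which differs from $b$. Thus, $0^\ast=\eee$. For $b\geq\eee$, put
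$b^\ast:=0$. Define two numbers in $[0,1)$ by
$$p:=\min(b,1/b),\qquad q:=\min(b^\ast,1/b^\ast).$$
For $m\in\mn$, put $\kappa_m:=mp^m|b^\ast-b|/b$ if $b>0$. If $b=0$, put
$\kappa_1:=\eee$ and $\kappa_m:=0$ for $m\geq2$. Finally, let
$$C(b):=\prod_{m\geq1}\frac{(1+p^m)^2(1-q^m)}{(1-p^m)(1-p^mq^m)+\kappa_m(1-q^m)}
\in(0,\infty).$$

\begin{theorem}\label{thm:main}
Let $k=k(t)$ be integers such that $k/t\to b\in(0,\infty)\setminus\{1\}$, or let
$k\equiv0$ and $b=0$. Then
\begin{equation}\label{eq:main}
\mmp\{Z(t)=k\}~\sim~C(b)\prod_{n\geq0,\,n\neq k}\frac{\lambda_k}{\lambda_k+\lambda_n},
\quad t\to\infty.
\end{equation}
The same asymptotic relation holds for $\mmp\{Z(t)\leq k\}$ if $b<1$, and for
$\mmp\{Z(t)\geq k\}$ if $b>1$. In particular,
\begin{equation}\label{eq:hole}
\mmp\{Z(t)=0\}~\sim~\frac1\eee\prod_{n\geq1}\frac{1-\eee^{-n}}{1+t^n/n!},
\quad t\to\infty.
\end{equation}
\end{theorem}

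\begin{remark}
The $n$th factor in \eqref{eq:main} is the probability that the $k$th term of $F$
exceeds the $n$th term in modulus on the circle $|z|=\sqrt t$. These events are
dependent, and the product is the probability that their decoupled versions all
occur. The theorem says that the true probability differs from this one by a constant
factor only.
\end{remark}

\begin{remark}
The theorem does not cover the cases $k/t\to1$, $k/t\to\infty$ and $1\leq k=o(t)$.
\end{remark}

\begin{example}
Let $b>\eee$. Then $p=1/b$, $q=0$ and $\kappa_m=mb^{-m}$. The product in
\eqref{eq:main} is equivalent to
$\prod_{m\geq1}(1+b^{-m})^{-2}\prod_{n<k}(\lambda_k/\lambda_n)$. Hence,
$$\mmp\{Z(t)=k\}~\sim~\prod_{m\geq2}\frac{1}{1+(m-1)b^{-m}}\,
\prod_{j=1}^k\Big(\frac tj\Big)^j,\quad t\to\infty.$$
\end{example}

\subsection{Asymptotic expansions}

Put $\vartheta(x):=\sum_{n\in\mathbb{Z}}\eee^{-(n-x)^2/2}$. This is a nonconstant
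function of period $1$. Below, $\zeta'(-1)$ is the derivative of the Riemann zeta
function at $-1$.

\begin{theorem}\label{thm:expansion}
{\rm (a)} As $t\to\infty$,
\begin{align*}
\log\mmp\{Z(t)=0\}=&-\frac{\eee^2}{4}t^2+\frac{\eee}{2}\,t\log(2\pi t)
-\frac18\log^2(2\pi t)-\frac1{12}\log t\\
&+\zeta'(-1)-\frac{13}{12}+2\sum_{m\geq1}\log(1-\eee^{-m})
-\log\vartheta\Big(\eee t-\frac12\log(2\pi t)\Big)+o(1).
\end{align*}
{\rm (b)} For $b>0$, $b\neq1$, as $t\to\infty$,
$$-\log\mmp\{Z(t)=\lfloor bt\rfloor\}=\Big|\int_b^{b^\ast}x\log x\,\dd x\Big|\,t^2+O(t).$$
\end{theorem}

\begin{remark}
The terms of order $t\log t$ distinguish the zeros from the Ginibre points. In
\eqref{eq:ginibre} such a term is present for all $b$, and it makes the deviation
less likely. For the zeros it is absent when $b>0$, and it makes a hole more likely.
\end{remark}

\section{Proofs}

\subsection{Notation and preliminaries}

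Let $k$ and $b$ be as in Theorem \ref{thm:main} and let $t$ be large. The letters
$c$ and $C$ denote positive constants which do not depend on $t$ and may change from
line to line. We write $\md$ for the open unit disk, $\mt$ for the unit circle and
$\Delta$ for the Vandermonde determinant. Integrals over $\mt$ are normalized. Put
$$S_0:=\log^3t,\qquad L:=\lceil\log^4t\rceil.$$

To treat the cases $b<1$ and $b>1$ together, define
$$g(z):=\lambda_k^{-1/2}z^{-k}F(\sqrt t\,z)\ \text{ if }b<1,\qquad
g(z):=\lambda_k^{-1/2}z^{k}F(\sqrt t/z)\ \text{ if }b>1.$$
Then $g(z)=\sum_{j\in\mathbb{Z}}a_jz^j$, where the $a_j$ are independent complex
Gaussian variables. Their variances are $v_j=\lambda_{k+j}/\lambda_k$ and
$v_j=\lambda_{k-j}/\lambda_k$, respectively, with $\lambda_n:=0$ for $n<0$. Let
$\ind f$ be the winding number of $f$ on $\mt$. Then $\ind g$ equals $Z(t)-k$ and
$k-Z(t)$, respectively. If $f$ is analytic in $\mathbb{C}\setminus\{0\}$, then
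$\ind f(\rho\,\cdot)$ is nondecreasing in $\rho$.

The sequence $(v_j)$ is log-concave and $v_0=1$. Put
$$M:=\max\{j:v_j\geq1\},\qquad\Pi:=\prod_{j=1}^Mv_j^{-1}.$$
By Stirling's formula, for every fixed $m\in\mn$,
\begin{equation}\label{eq:v1}
M/t\to|b^\ast-b|,\qquad v_{-m}\to p^m,\qquad1/v_m\to p^m,\qquad v_{j+1}/v_j\to q.
\end{equation}
The last limit is uniform over those $j$ for which $|j-M|\leq L$ and $v_j>0$. By
log-concavity,
\begin{equation}\label{eq:v2}
v_{-j}+v_{M+1+j}\leq C\eee^{-cj}\quad(j\geq0),\qquad
c\,\eee^{c\min(j,M-j)}\leq v_j\leq\eee^{Ct}\quad(0\leq j\leq M).
\end{equation}
In particular, $\Pi\geq\eee^{-Ct^2}$, and the right-hand side of \eqref{eq:main},
which is
$$\mathcal{P}:=C(b)\prod_{j\neq0}(1+v_j)^{-1},$$
lies between $c\Pi$ and $C\Pi$. We shall prove that
\begin{equation}\label{eq:target}
\mmp\{\ind g\leq0\}\sim\mathcal{P}.
\end{equation}
This suffices. Indeed, for $b>0$ we may apply \eqref{eq:target} with the neighboring
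value of $k$, which gives
$\mmp\{\ind g<0\}\leq C\prod_{j=0}^M(v_{-1}/v_j)=Cv_{-1}^{M+1}\Pi=o(\Pi)$. For $k=0$
the index is never negative.

Passing from $g$ to $g(\rho\,\cdot)$ with $|\log\rho|\leq t^{-4}$ amounts to changing
$t$ by $O(t^{-3})$. When doing so we keep $k$, $M$, $S_0$ and $L$ fixed. Relations
\eqref{eq:v1} and \eqref{eq:v2} persist, and $\Pi$ and $\mathcal{P}$ change by a
factor $1+o(1)$. All the estimates below are uniform in such $\rho$.

For $K\in\mn$, put $g_K(z):=\sum_{j=-K}^{M+K}a_jz^j$. Let $-R$ and $N$ be the smallest
and the largest index in this sum with $v_j>0$, and let $d:=R+N$. For
$\beta(z)=\sum_{j=-R}^N\beta_jz^j$, put $\cE(\beta):=\sum_j|\beta_j|^2/v_j$. Change
variables from the coefficients of $g_K$ to its zeros and its leading coefficient,
and integrate out the latter. This shows that the zeros $\zeta_1,\ldots,\zeta_d$,
taken in random order, have the density
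\begin{equation}\label{eq:density}
\pi^{-d}\prod_{j=-R}^Nv_j^{-1}\cdot|\Delta(\zeta)|^2\,
\cE\Big(z^{-R}\prod_{i}(z-\zeta_i)\Big)^{-(d+1)}.
\end{equation}
If $\ind g_K=-\ell$, then $g_K$ has $R-\ell$ zeros $z_i\in\md$ and $N+\ell$ zeros
$1/w_j$ with $w_j\in\md$. We write
\begin{equation}\label{eq:factor}
g_K(z)=a_\ast z^{-\ell}\gamma(z)Q(z),\qquad\gamma(z):=\prod_i(1-z_i/z),\qquad
Q(z):=\prod_j(1-w_jz)=\eee^{u(z)},
\end{equation}
where $u(z)=\sum_{m\geq1}u_mz^m$ and $\log|a_\ast|=\int_\mt\log|g_K|$. In these
variables,
\begin{equation}\label{eq:jacobian}
|\Delta(\zeta)|^2\dd\zeta=|\Delta(z)\Delta(w)|^2\prod_{i,j}|1-z_iw_j|^2
\prod_j|w_j|^{-2(d+1)}\,\dd z\,\dd w.
\end{equation}

\subsection{A bound obtained by decoupling}

Put $\varepsilon:=t^{-12}$. We call a function {\it regular} if it has no zeros in the
annulus $\{|\log|z||\leq\varepsilon\}$. Let
$\osc f:=\max_\mt\log|f|-\min_\mt\log|f|$. The next bound is useful because it loses
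only a polynomial factor for each coefficient outside $[0,M]$, and nothing for the
others.

\begin{lemma}\label{lem:apriori}
For all $K\in\mn$, all integers $\ell\geq0$ and all $S\geq0$,
$$\mmp\{g_K\text{ is regular},\ \ind g_K=-\ell,\ \osc g_K\geq S\}
\leq\Pi\exp\Big(CK\log d-c\ell t-\frac{cS^2}{\log d}\Big).$$
\end{lemma}

\begin{proof}
{\sc Step 1: a determinantal majorant.} Define radii by
$$\rho_j^2:=v_j/v_{j+1}\ \ (-R\leq j\leq0),\qquad\rho_j:=\rho_0\ \ (1\leq j\leq M),
\qquad\rho_j^2:=v_{j-1}/v_j\ \ (M<j\leq N).$$
They are nondecreasing in $j$, $\rho_0\leq\eee^{-c}$ and $|\log\rho_j|\leq C\log d$.
If $j\notin[1,M]$, then $v_i\rho_j^{2i}\leq v_j\rho_j^{2j}$ for all $i$, by
log-concavity. For $\beta(z)=z^{-R}\prod_i(z-\zeta_i)$, Parseval's identity, Jensen's
inequality and Jensen's formula therefore give
$$\cE(\beta)\geq\frac{1}{v_j\rho_j^{2j}}\int_\mt|\beta(\rho_j\,\cdot)|^2
\geq\frac{\prod_i\max(\rho_j,|\zeta_i|)^2}{v_j\rho_j^{2(j+R)}}.$$
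Use this once for each $j\notin[0,M]$ and $M+1$ times for $j=0$. We conclude that the
density \eqref{eq:density} does not exceed
$\Pi W\pi^{-d}|\Delta(\zeta)|^2\prod_i\omega(\zeta_i)$, where
$$\omega(\zeta):=\prod_{j=-R}^N\max(\rho_j,|\zeta|)^{-2},\qquad
W:=\rho_0^{2R(M+1)}\prod_{j\notin[0,M]}\rho_j^{2(j+R)}.$$

{\sc Step 2: moments.} For $-R\leq j<N$, let $m_j^-$ and $m_j^+$ be the integrals of
$\pi^{-1}|\zeta|^{2(j+R)}\omega(\zeta)$ over $\md$ and over its complement. Put
$T_j:=\prod_{i>j}\rho_i^{-2}$. We have $|\zeta|^{2(j+R+1)}\omega(\zeta)\leq T_j$
everywhere. Outside the annulus $\rho_{-R}\leq|\zeta|\leq\rho_N$, the left-hand side
decays at least quadratically as $|\zeta|$ tends to $0$ or $\infty$. Hence,
$$m_j^\pm\leq CT_j\log d\quad\text{for all }j,\qquad
m_j^+\leq\frac{T_M}{M-j}\quad\text{for }j<M.$$
Counting how often each $\rho_i$ occurs shows that
$W\,T_M^M\prod_{j=-R}^{-1}T_j\prod_{j=M}^{N-1}T_j=1$. Also,
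$T_M/T_j\leq\rho_0^{2(M+1)}$ for $j<0$. Consequently,
\begin{equation}\label{eq:moments}
d!\,W\prod_{j=-R}^{-\ell-1}m_j^-\prod_{j=-\ell}^{N-1}m_j^+
\leq\frac{d!}{M!}(C\log d)^{2K}\rho_0^{2(M+1)\ell}\leq\eee^{CK\log d-c\ell t}.
\end{equation}

{\sc Step 3: exponential moments.} Fix $x\in\mt$ and $\tau\in\mathbb{R}$. Put
$r:=1-\varepsilon/d$ and
$$X(x):=\sum_i\log|1-rz_i\bar x|+\sum_j\log|1-rw_jx|.$$
We integrate $\eee^{2\tau X(x)}$ against the majorant, using \eqref{eq:jacobian}.
There are $d!/((R-\ell)!(N+\ell)!)$ ways of choosing the zeros that lie in $\md$.

We integrate over the $w_j$ first. The measure
$\pi^{-1}|w|^{-2(d+1)}\omega(1/w)\dd w$ on $\md$ has radial moments
$m^+_{N-1},m^+_{N-2},\ldots$ Apply Proposition \ref{prop:schur}(a) with
$\eee^{h(w)}=(1-rxw)^\tau\prod_i(1-z_iw)$. Here,
$$\sum_{m\geq1}m|h_m|^2=-\tau^2\log(1-r^2)-2\tau\sum_i\log|1-rz_i\bar x|
-\sum_{i,i'}\log|1-z_i\bar z_{i'}|.$$
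The middle term cancels the contribution of the $z_i$ to $2\tau X(x)$. What remains is
$(1-r^2)^{-\tau^2}\prod_{j=-\ell}^{N-1}m_j^+$ times
$$\frac{1}{(R-\ell)!}\int|\Delta(z)|^2\prod_{i,i'}(1-z_i\bar z_{i'})^{-1}
\prod_i\frac{\omega(z_i)\dd z_i}{\pi}.$$
By regularity, this integral is taken over $|z_i|\leq\eee^{-\varepsilon}$. The double
product equals $\sum_\mu|s_\mu(z)|^2$. Thus, by \eqref{eq:orth}, the last display is
at most
$$\prod_{j=-R}^{-\ell-1}m_j^-\sum_\mu\eee^{-2\varepsilon|\mu|}
\leq(1-\eee^{-2\varepsilon})^{-K}\prod_{j=-R}^{-\ell-1}m_j^-,$$
where $\mu$ runs over the partitions with at most $R-\ell$ parts. Together with
\eqref{eq:moments} and $d\geq ct$, this yields
$$\me\big[\eee^{2\tau X(x)};\ g_K\text{ is regular},\ \ind g_K=-\ell\big]
\leq\Pi\exp(CK\log d-c\ell t+C\tau^2\log d).$$

{\sc Step 4.} If $g_K$ is regular, $y\in\mt$ and $|x-y|\leq\varepsilon/d$, then
$|X(x)-\log|g_K(y)/a_\ast||\leq C$, because each of the $d$ summands changes by
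$O(1/d)$. Thus, $\osc g_K\geq S$ forces $|X(x)|\geq S/2-C$ for some $x$ in a fixed set
of at most $Cd/\varepsilon$ points. It remains to use Markov's inequality with
$\tau=\pm cS/\log d$, or with $\tau=0$ if $S$ is bounded.
\end{proof}

\subsection{Reduction to a polynomial}

Let $C_1$ be a sufficiently large constant. A polynomial $Q=\eee^u$ as in
\eqref{eq:factor} will be called {\it good} if
$$|u_m|\leq C_1S_0\quad\text{for all }m\in\mn\qquad\text{and}\qquad
\max_\mt|Q|\leq\eee^{L^2}.$$
Let $\mathcal{G}_\rho$ be the event that $g_L(\rho\,\cdot)$ has index $0$ and that its
factor $Q$ is good. Put $\delta:=t^{-4}$.

\begin{lemma}\label{lem:reduction}
As $t\to\infty$,
$$(1-o(1))\mmp(\mathcal{G}_{\eee^\delta})-o(\Pi)\leq\mmp\{\ind g\leq0\}
\leq(1+o(1))\sup_{|\log\rho|\leq\delta}\mmp(\mathcal{G}_\rho)+o(\Pi).$$
\end{lemma}

\begin{proof}
Let $\Omega$ be the event that $|\xi_n|\leq t^2+n$ for all $n$,
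$|\xi_0|\geq\eee^{-t^3}$ and $\max_{0\leq j\leq M}|a_j|\geq1/2$. Then
$\mmp(\Omega^c)\leq C\eee^{-t^3}+4^{-M}\Pi=o(\Pi)$. Let $f$ stand for either $g$ or
$g_L$. On $\Omega$, the function $f$ has at most $Ct^3$ zeros in $\{1/2<|z|<2\}$; for
$f=g$ this follows from Jensen's formula for $F$. Also, on $\Omega$ and for
$|\log|z||\leq2\delta$, \eqref{eq:v2} gives
\begin{equation}\label{eq:tails}
\log|f(z)|\leq Ct,\qquad|g(z)-g_K(z)|\leq t^C\eee^{-cK}\quad(K\in\mn).
\end{equation}

Let $\mathcal{A}_\rho(f)$ be the intersection of $\Omega$ with the event that
$f(\rho\,\cdot)$ has a nonpositive index and no zeros in $\{|\log|z||\leq t^{-10}\}$.
We claim that, uniformly in $|\log\rho|\leq\delta$,
\begin{equation}\label{eq:claim}
\mmp\big(\mathcal{A}_\rho(f)\setminus
(\mathcal{G}_\rho\cap\{\ind g(\rho\,\cdot)=0\})\big)=o(\Pi).
\end{equation}
To simplify the notation we take $\rho=1$.

Suppose that $\mathcal{A}_1(f)$ occurs and that $\osc f\leq2S$ for some $S\geq S_0$.
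Since $\max_\mt|f|\geq1/3$, we have $\log|f|\geq-2S-2$ on $\mt$. Harnack's inequality
for the positive harmonic function $Ct-\log|f|$ then gives
\begin{equation}\label{eq:lower}
|f(z)|\geq\eee^{-3S},\qquad|\log|z||\leq\varepsilon.
\end{equation}
If moreover $\osc f\geq S$, take $K=\lceil C_2S\rceil$ with a large constant $C_2$,
and replace $K$ by $\min(K,L)$ when $f=g_L$. By \eqref{eq:tails} and
\eqref{eq:lower}, $|f-g_K|\leq|f|/2$ for $|\log|z||\leq\varepsilon$. Thus $g_K$ is
regular, $\ind g_K\leq0$ and $\osc g_K\geq S/2$. By Lemma \ref{lem:apriori}, this has
probability at most
$$\Pi\exp\big(CS\log(t+S)-cS^2/\log(t+S)\big)\leq\Pi\eee^{-S}.$$
Summing over $S=S_0,2S_0,4S_0,\ldots$, we see that we may assume $\osc f<S_0$.

Now \eqref{eq:tails} and \eqref{eq:lower} with $S=S_0$ show that $g$ and $g_L$ have the
same index, that $g_L$ is regular and that $\osc g_L\leq S_0+2$. By Lemma
\ref{lem:apriori}, a negative index has probability at most
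$\Pi\eee^{CL\log t-ct}=o(\Pi)$. So let $\ind g_L=0$. We have to check that $Q$ is good.

We have $|a_\ast|\geq c\,\eee^{-S_0}$. On the circle $|z|=\rho_0$ we have
$|g_L|\leq t^C$, by the definition of $\Omega$ and of $\rho_0$. Hence,
$\log|g_L/a_\ast|\leq2S_0$ on the circles $|z|=y$ for $y\in\{\rho_0,1\}$. The mean
value of $\log|g_L/a_\ast|$ over such a circle is $\sum_i\log^+(|z_i|/y)\geq0$.
Therefore its $L^1$-norm there is at most $4S_0$, and
$\sum_i\log^+(|z_i|/\rho_0)\leq2S_0$. Its $m$th Fourier coefficient, multiplied by
$2y^m$, equals
$$y^{2m}u_m-\frac1m\sum_i\bar z_i^{\,m}\min(1,y/|z_i|)^{2m}.$$
Subtracting these expressions for $y=1$ and $y=\rho_0$, we obtain
$$(1-\rho_0^{2m})|u_m|\leq16S_0+2\sum_i\log^+(|z_i|/\rho_0)\leq20S_0.$$
Finally, by regularity,
$|Q|=|g_L/(a_\ast\gamma)|\leq\eee^{2S_0}(2/\varepsilon)^L\leq\eee^{L^2}$ on $\mt$.
This proves \eqref{eq:claim}.

Let $\log\rho$ be uniformly distributed on $[-\delta,0]$. For each outcome in
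$\Omega\cap\{\ind g\leq0\}$, the event $\mathcal{A}_\rho(g)$ occurs for all $\rho$
except a fraction $O(t^3t^{-10}/\delta)=o(1)$. Averaging \eqref{eq:claim} over $\rho$
gives the upper bound. For the lower bound, let $\log\rho$ be uniform on $[0,\delta]$.
On $\Omega\cap\mathcal{G}_{\eee^\delta}$, the event $\mathcal{A}_\rho(g_L)$ occurs for
all $\rho$ except a fraction $o(1)$. Now use \eqref{eq:claim} and the fact that
$\ind g(\rho\,\cdot)=0$ implies $\ind g\leq0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Lemma \ref{lem:reduction} and the uniformity in $\rho$, it remains to show that
$\mmp(\mathcal{G}_1)\sim\mathcal{P}$. From now on $K=L$. Thus, $R=L$ if $b>0$ and
$R=0$ if $b=0$.

Let $\mathbb{G}_N$ be the set of polynomials of degree at most $N$ which equal $1$ at
the origin and have no zeros in $\overline\md$. In the space of coefficients it has
volume $\pi^N/N!$, see Proposition \ref{prop:cohn}. Let $Q$ be uniformly distributed
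on $\mathbb{G}_N$. The measures $|\Delta(z)|^2\dd z/R!$ and $|\Delta(w)|^2\dd w/N!$
correspond to Lebesgue measure on the coefficients of $\gamma$ and $Q$. Hence,
\eqref{eq:density} and \eqref{eq:jacobian} give
\begin{equation}\label{eq:exact}
\mmp(\mathcal{G}_1)=\prod_{j=1}^Nv_j^{-1}\cdot\me[I(Q);\ Q\text{ is good}],
\end{equation}
where
$$I(Q):=\frac{d!}{N!\,\pi^R}\prod_{j=-R}^{-1}v_j^{-1}\int\prod_i|Q(z_i)|^2\,
\cE(\gamma Q)^{-(d+1)}\dd\gamma$$
and the integral extends over all $\gamma$ with $z_1,\ldots,z_R\in\md$.

We need some more notation. Put $n:=N-M+L\leq2L$ and $D_i:=1/v_{N-i}$ for
$0\leq i<n$. Let $D$ be the diagonal matrix with these entries. For a power series
$f(w)=\sum_if_iw^i$, put $\|f\|_D^2:=\sum_{i<n}D_i|f_i|^2$. Since the $D_i$ decrease,
$\|f\|_D^2$ is a positive linear combination of the sums $\sum_{i\leq l}|f_i|^2$. It
follows that
\begin{equation}\label{eq:multiplier}
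\|\chi f\|_D\leq\|f\|_D\sup_\md|\chi|
\end{equation}
for every bounded analytic function $\chi$ on $\md$.

Put $\theta:=(v_{-1}/v_1)^{1/2}$, so that $\theta\to p$. Let
$\kappa_m(t):=Nm\theta^m/k$ if $b>0$. If $b=0$, let $\kappa_1(t):=N/t$ and
$\kappa_m(t):=0$ for $m\geq2$. In both cases $\kappa_m(t)\to\kappa_m$. For
$Q=\eee^u\in\mathbb{G}_N$, define $Q^\#(w):=w^N\overline{Q(1/\bar w)}$ and
$$B:=Q^\#/Q,\qquad h(w):=u(w)-u(\theta w),\qquad
\Psi(u):=\exp\Big(\sum_{m\geq1}m(\theta^m-\kappa_m(t))|u_m|^2\Big).$$

The first lemma integrates out the zeros inside the disk.

\begin{lemma}\label{lem:inner}
Let $\eta:=t^{-1/3}$. Uniformly over good $Q$,
$$I(Q)\leq(1+o(1))\Psi(u)\exp\big(-(1-\eta)N\|B\eee^h\|_D^2\big)+\eee^{-L^4}.$$
If, in addition, $\max_\mt|Q|\leq\eee^{S_0}$, then
$$I(Q)\geq(1-o(1))\Psi(u)\exp\big(-(1+\eta)N\|B\eee^h\|_D^2\big).$$
\end{lemma}

\begin{proof}
Write $\beta:=\gamma Q$ and $\cE:=\cE(\beta)$. The region $\cE>1+L^5/N$ contributes at
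most $\eee^{CL^2+2L^3-L^5/2}\leq\eee^{-L^4}$ to $I(Q)$. We shall see that $\cE\geq1$.
Hence, on the complementary region, $\cE^{-(d+1)}=(1+o(1))\eee^{-N(\cE-1)}$. For the
lower bound we use $\cE^{-(d+1)}\geq\eee^{-(d+1)(\cE-1)}$. Note also that
\begin{equation}\label{eq:middle}
\sum_{L<j\leq M-L}|\beta_j|^2/v_j\leq C\eee^{-cL}\max_\mt|\beta|^2.
\end{equation}

\noindent{\sc Case $b=0$.} Here $\beta=Q$, $\theta=0$ and $I(Q)=\cE^{-(N+1)}$. Since
$|Q|\leq C$ for $|z|\leq1/S_0$, we have $|\beta_j|\leq CS_0^j$. Thus,
$$\sum_{j\leq L}|\beta_j|^2/v_j=1+|u_1|^2/t+o(1/t).$$
The terms with $j>M-L$ add up to $\|Q^\#\|_D^2=\|B\eee^h\|_D^2$. Together with
\eqref{eq:middle}, this proves both bounds.

\noindent{\sc Case $b>0$.} Let $\|\beta\|_\theta^2:=\sum_j\theta^j|\beta_j|^2$ be the
mean value of $|\beta|^2$ over the circle $|z|=\sqrt\theta$. By log-concavity,
$v_j^{-1}\geq\theta^j$ for all $j$. Thus all the terms in
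\begin{equation}\label{eq:split}
\cE=\|\beta\|_\theta^2+\sum_j(v_j^{-1}-\theta^j)|\beta_j|^2
\end{equation}
are nonnegative. By Jensen's inequality and Jensen's formula, $\|\beta\|_\theta\geq1$.

Put $\tilde Q(z):=\exp(\sum_m\bar u_m\theta^mz^{-m})$. Then $|\tilde Q|=|Q|$ on the
circle $|z|=\sqrt\theta$. Let $\gamma^0$ be the Taylor polynomial of $1/\tilde Q$ of
degree $L$ in the variable $1/z$. Since $|\log\tilde Q|\leq CS_0$ for
$|z|\geq\theta^{7/8}$, and $S_0=o(L)$,
\begin{equation}\label{eq:taylor}
\gamma^0\tilde Q=1+O(\eee^{-cL}),\qquad|z|\geq\theta^{3/4}.
\end{equation}
Write $\gamma=(1+\phi)\gamma^0$. The function $\phi$ is analytic for
$|z|\geq\theta^{3/4}$ and vanishes at infinity. Hence,
\begin{equation}\label{eq:norm}
\|\beta\|_\theta^2=(1+O(\eee^{-cL}))(1+\|\phi\|_\theta^2).
\end{equation}
Thus the region $\cE\leq1+L^5/N$ is contained in the ball
$\|\phi\|_\theta^2\leq2L^5/N$. On this ball, with $\epsilon:=L^{5/2}N^{-1/2}$, we have
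$\phi=O(\epsilon)$ for $|z|\geq\theta^{1/4}$. In particular, all the zeros of $\gamma$
lie in $|z|<\theta^{1/4}$, so the ball is contained in the domain of integration. We
make three estimates on the ball.

First, comparing the Laurent coefficients of $\log\gamma$ and $-\log\tilde Q$ gives
$\sum_iz_i^m=m\theta^m\bar u_m+O(m\epsilon\theta^{m/4})$. Therefore,
\begin{equation}\label{eq:resultant}
\prod_i|Q(z_i)|^2=\exp\Big(2\,{\rm Re}\sum_mu_m\sum_iz_i^m\Big)
=(1+o(1))\exp\Big(2\sum_mm\theta^m|u_m|^2\Big).
\end{equation}

Second, the explicit form of $v_j$ gives, both for $b<1$ and for $b>1$,
\begin{equation}\label{eq:curvature}
v_j^{-1}=\theta^j\Big(1+\frac{j^2}{2k}+O\Big(\frac{L^4}{k^2}\Big)\Big),
\qquad|j|\leq L.
\end{equation}
Put $U:=Q/\tilde Q=\sum_jU_jz^j$. Then $\|\beta-U\|_\theta=O(\epsilon)$. The function
$U$ is bounded by $\eee^{CS_0}$ for $\theta^{3/4}\leq|z|\leq\theta^{1/4}$, so that
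$\sum_{|j|>L}j^2\theta^j|U_j|^2=O(\eee^{-cL})$. On the circle $|z|=\sqrt\theta$ we have
$U=\exp(2i\,{\rm Im}\,u)$. Parseval's identity for the angular derivative gives
$\sum_jj^2\theta^j|U_j|^2=2\sum_mm^2\theta^m|u_m|^2$. Consequently,
$$N\sum_{|j|\leq L}(v_j^{-1}-\theta^j)|\beta_j|^2=\sum_mm\kappa_m(t)|u_m|^2+o(1).$$

Third, $\theta^jv_j\leq\eee^{-ct}$ for $j>M-L$, and $\bar\beta_{N-i}$ is the
coefficient of $w^i$ in $\overline{\gamma(1/\bar w)}\,Q^\#(w)$. By \eqref{eq:taylor},
$\overline{\gamma(1/\bar w)}=(1+O(\epsilon))/Q(\theta w)$ on $\md$. Hence, by
\eqref{eq:multiplier},
$$\sum_{j>M-L}(v_j^{-1}-\theta^j)|\beta_j|^2=(1+O(\epsilon))\|B\eee^h\|_D^2.$$

The remaining terms in \eqref{eq:split} are nonnegative. By \eqref{eq:middle}, their
sum is $O(\eee^{-cL})$ if $\max_\mt|Q|\leq\eee^{S_0}$. Thus, apart from these terms,
$$N(\cE-1)=N\|\phi\|_\theta^2+\sum_mm\kappa_m(t)|u_m|^2
+(1+O(\epsilon))N\|B\eee^h\|_D^2+o(1).$$

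It remains to integrate $\exp(-N\|\phi\|_\theta^2)$ over the ball. This is a Gaussian
integral in $L$ complex dimensions, and the ball carries all but a fraction $o(1)$ of
its mass. The full integral is $(\pi/N)^L$ divided by the Gram determinant of
$z^{-1}/\gamma^0,\ldots,z^{-L}/\gamma^0$ in the norm $\|\cdot\|_\theta$. By
Proposition \ref{prop:szego} and \eqref{eq:taylor}, this determinant equals
$$(1+o(1))\,\theta^{-L(L+1)/2}\exp\Big(\sum_mm\theta^m|u_m|^2\Big).$$
Finally, $d!/N!\sim N^L$, and $\prod_{j=-L}^{-1}v_j^{-1}\sim\theta^{-L(L+1)/2}$ by
\eqref{eq:curvature}. Combining these facts with \eqref{eq:resultant} and
$\epsilon=o(\eta)$ proves both bounds.
\end{proof}

Next, we integrate out the last $n$ Schur parameters of $Q$. Let
$Q_0,\ldots,Q_N=Q$ and $\alpha_1,\ldots,\alpha_N$ be as in Proposition
\ref{prop:cohn}. Put $Q^0:=Q_{N-n}=\exp(u^0)$ and $h^0(w):=u^0(w)-u^0(\theta w)$. The
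polynomial $Q^0$ is uniform on $\mathbb{G}_{M-L}$ and independent of
$\alpha:=(\alpha_{N-n+1},\ldots,\alpha_N)$. Let $H$ be the lower triangular
$n\times n$ Toeplitz matrix of multiplication by $\exp(h^0)$ modulo $w^n$. Put
$$Y_t:=\Psi(u^0)\,\frac{\det({\rm Id}+D)}{\det({\rm Id}+H^\ast DH)}.$$

\begin{lemma}\label{lem:outer}
There are events $\mathcal{B}_t$ with $\mmp(\mathcal{B}_t)\to1$ such that
$$(1-o(1))\me[Y_t;\mathcal{B}_t]\leq\det({\rm Id}+D)\,\me[I(Q);\ Q\text{ is good}]
\leq(1+o(1))\me[Y_t]+o(1).$$
\end{lemma}

\begin{proof}
Put $a:=L^3N^{-1/2}$. Some coordinate of $\alpha$ exceeds $a$ in modulus with
probability at most $\eee^{-L^6/2}$. We have $\Psi(u)\leq\eee^{CS_0^2}$ for good $Q$,
and $\det({\rm Id}+D)\leq\eee^{CL^2\log t}$. Thus both this event and the term
$\eee^{-L^4}$ in Lemma \ref{lem:inner} contribute $o(1)$. We may therefore let
$\alpha$ range over the polydisk of radius $a$. There its density is
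$(1+o(1))(N/\pi)^n\eee^{-N|\alpha|^2}$.

The functions $B_j:=Q_j^\#/Q_j$ are bounded by $1$ on $\md$ and satisfy
$$Q_j=Q_{j-1}(1+\alpha_jwB_{j-1}),\qquad
B_j=\bar\alpha_j+\frac{(1-|\alpha_j|^2)wB_{j-1}}{1+\alpha_jwB_{j-1}}.$$
By the first formula, $u=u^0+O(La)$ on $\overline\md$. Hence,
$\Psi(u)=(1+o(1))\Psi(u^0)$ for good $Q$, and $\eee^h=(1+O(La))\exp(h^0)$ on $\md$.

Let $\sigma=(\sigma_0,\ldots,\sigma_{n-1})$ be the first Taylor coefficients of
$B=B_N$. By the second formula, they do not change if $B_{N-n}$ is replaced by $0$,
and $\sigma_i$ equals $\bar\alpha_{N-i}\prod_{l<i}(1-|\alpha_{N-l}|^2)$ plus a function
of $\alpha_N,\ldots,\alpha_{N-i+1}$. With $B_{N-n}$ replaced by $0$, all the $B_j$ are
$O(La)$, whence $\sigma_i=\bar\alpha_{N-i}+O(L^4a^3)$. Thus the map
$\alpha\mapsto\sigma$ is triangular and injective, and its Jacobian has modulus
$1+o(1)$. Its image contains the polydisk of radius $a/2$, and
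$N|\sigma|^2=N|\alpha|^2+o(1)$. By \eqref{eq:multiplier},
$$\|B\eee^h\|_D^2=(1+O(La))\,\sigma^\ast H^\ast DH\sigma.$$
For $y=1+O(\eta)$,
$$\Big(\frac N\pi\Big)^n\int_{\mathbb{C}^n}
\eee^{-N|\sigma|^2-yN\sigma^\ast H^\ast DH\sigma}\dd\sigma
=\frac{1}{\det({\rm Id}+yH^\ast DH)}=\frac{1+o(1)}{\det({\rm Id}+H^\ast DH)},$$
because $n\eta\to0$. The covariance matrix of this Gaussian integrand is at most
${\rm Id}/N$, so the polydisk of radius $a/2$ carries all but a fraction $o(1)$ of the
integral. The upper bound now follows from Lemma \ref{lem:inner}.

For the lower bound, take $\mathcal{B}_t:=\{\max_\mt|Q^0|\leq N^2\}$. We have
$\me\int_\mt|Q^0|^2=\prod_{j\leq N-n}(1+\me|\alpha_j|^2)\leq N$, and so
$\mmp(\mathcal{B}_t)\to1$. Since $\int_\mt\log|Q^0|=0$, on $\mathcal{B}_t$ we have
$|u^0_m|\leq8\log N$ for all $m$. Thus $Q$ is good and $\max_\mt|Q|\leq\eee^{S_0}$,
so the second part of Lemma \ref{lem:inner} applies.
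\end{proof}

\begin{lemma}\label{lem:limit}
The variables $Y_t$ are uniformly integrable for large $t$, and
$$\lim_{t\to\infty}\me[Y_t]=\prod_{m\geq1}
\Big(1-p^m+\kappa_m+\frac{(1-p^m)^2q^m}{1-q^m}\Big)^{-1}.$$
\end{lemma}

\begin{proof}
Fix numbers $q_1$ and $q_2$ with $\max(p,q)<q_1<q_2<1$. The reciprocals of the zeros of
$Q^0$ have a density proportional to $|\Delta(w)|^2$ on $\md^{M-L}$. Apply Proposition
\ref{prop:schur}(a) to the uniform measure on $\md$, whose radial moments are
$1/(j+1)$. For every finitely supported sequence $(x_m)$ we obtain
$$\me\Big[\exp\Big(2\,{\rm Re}\sum_mmx_mu^0_m\Big)\Big]
\leq\exp\Big(\sum_mm|x_m|^2\Big),$$
and the left-hand side converges to the right-hand side as $t\to\infty$. Hence, the
variables $\sqrt m\,u_m^0$ converge jointly in distribution to independent standard
complex Gaussian variables $G_m$. Averaging the inequality over independent Gaussian
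$x_m$ of variances $q_2^m/m$ gives
\begin{equation}\label{eq:ui}
\me\Big[\exp\Big(\sum_mmq_2^m|u_m^0|^2\Big)\Big]\leq\prod_m(1-q_2^m)^{-1}.
\end{equation}

Let $A$ be a random subset of $\{0,\ldots,n-1\}$ which contains each $i$ independently
with probability $D_i/(1+D_i)$. If $|A|=l$, write $A=\{\mu_i+l-i:1\leq i\leq l\}$ for a
partition $\mu=\mu(A)$. Expand $\det({\rm Id}+DHH^\ast)$ in principal minors, and use
the Cauchy--Binet and Jacobi--Trudi formulas. This gives
\begin{equation}\label{eq:minors}
\frac{\det({\rm Id}+H^\ast DH)}{\det({\rm Id}+D)}=\sum_\mu\mmp\{\mu(A)=\mu\}
\sum_{\nu\subset\mu}|s_{\mu/\nu}[h^0]|^2.
\end{equation}
The term $\nu=\mu$ shows that this ratio is at least $1$. Therefore
$Y_t\leq\exp(\sum_mmq_1^m|u^0_m|^2)$, and uniform integrability follows from
\eqref{eq:ui}.

Given $|A|=l$, the partition $\mu(A)$ ranges over the partitions contained in an
$l\times(n-l)$ rectangle. Its law is proportional to
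$\prod_{i\leq l}D_{\mu_i+l-i}/D_{l-i}$. By \eqref{eq:v1}, $D_{i+1}/D_i\to q$ uniformly
in $i$. Hence, $\mmp\{\mu(A)=\mu\}\leq q_1^{|\mu|}$ for large $t$. If $q>0$, then
$n=2L$ and $|A|-L$ is tight by \eqref{eq:v2}, so both sides of the rectangle tend to
infinity in probability. Thus, whether $q>0$ or $q=0$,
$$\lim_{t\to\infty}\mmp\{\mu(A)=\mu\}=q^{|\mu|}\prod_{m\geq1}(1-q^m).$$
By Proposition \ref{prop:schur}(b), the ratio in \eqref{eq:minors} equals
$$\exp\Big(\sum_m\frac{mq^m}{1-q^m}|h_m^0|^2\Big)+o(1).$$
This is uniform on the sets where $\sum_mmq_2^m|u^0_m|^2$ is bounded, because
Proposition \ref{prop:schur}(b) with $q_2$ controls the tail of the sum over $\mu$.
Since $h_m^0=(1-\theta^m)u_m^0$, we conclude from \eqref{eq:ui} that $Y_t$ converges in
distribution to
$$\exp\Big(\sum_m\Big(p^m-\kappa_m-\frac{(1-p^m)^2q^m}{1-q^m}\Big)|G_m|^2\Big).$$
The expectation of this variable is the product in the statement.
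\end{proof}

We can now finish. By \eqref{eq:v1} and \eqref{eq:v2},
$$\frac{\prod_{j=1}^Nv_j^{-1}}{\det({\rm Id}+D)}
=\prod_{j=1}^{M-L}v_j^{-1}\prod_{j=M-L+1}^N(1+v_j)^{-1}
\sim\prod_{m\geq1}(1+p^m)^2\prod_{j\neq0}(1+v_j)^{-1}.$$
Also,
$$1-p^m+\frac{(1-p^m)^2q^m}{1-q^m}=\frac{(1-p^m)(1-p^mq^m)}{1-q^m}.$$
Hence, \eqref{eq:exact} and Lemmas \ref{lem:outer} and \ref{lem:limit} give
$\mmp(\mathcal{G}_1)\sim\mathcal{P}$. This establishes \eqref{eq:target}, and with it
\eqref{eq:main}. For $b=0$ we have $q=1/\eee$ and $1+\eee(1-q)=\eee$. Thus
$C(0)=\eee^{-1}\prod_m(1-\eee^{-m})$, which gives \eqref{eq:hole}. \qed

\subsection{Proof of Theorem \ref{thm:expansion}}

(a) Put $\Lambda:=\frac12\log(2\pi t)$, $P_0:=\prod_{m\geq1}(1-\eee^{-m})$ and
$\Sigma(n):=\sum_{i=1}^n\log\lambda_i$. Let $M$ be the largest $n$ with
$\lambda_n\geq1$. Then $M=\eee t+O(\log t)$, $1\leq\lambda_M\leq C$ and
$\lambda_{M+j}\sim\lambda_M\eee^{-j}$ for every fixed $j\in\mathbb{Z}$. By
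\eqref{eq:v2} and Jacobi's triple product identity,
$$\prod_{n\geq1}(1+\lambda_n)\sim\eee^{\Sigma(M)}
\prod_{j\geq1}(1+\lambda_M\eee^{-j})(1+\lambda_M^{-1}\eee^{1-j})
=\frac{\eee^{\Sigma(M)}}{P_0}\sum_{j\in\mathbb{Z}}\lambda_M^j\eee^{-j(j+1)/2}.$$
For fixed $j$,
$\eee^{\Sigma(M)}\lambda_M^j\eee^{-j(j+1)/2}\sim\eee^{\Sigma(M+j)}$. With $y:=n+1$, the
expansion of the Barnes function $G(y+1)=\prod_{i\leq n}i!$, see
\cite[Section 5.17]{DLMF}, gives
$$\Sigma(n)=\frac{y^2}{2}\log\frac ty+\frac{3y^2}{4}-\Lambda y+\frac{\log y}{12}
-\zeta'(-1)+o(1).$$
For $y=\eee t+O(\log t)$, Taylor's formula turns this into
$\Sigma(n)=\Sigma_\ast-(y-\eee t+\Lambda)^2/2+o(1)$, where
$$\Sigma_\ast:=\frac{\eee^2t^2}{4}-\eee t\Lambda+\frac{\Lambda^2}{2}
+\frac{1+\log t}{12}-\zeta'(-1).$$
Since $\log\lambda_M$ is bounded, so is $M-\eee t+\Lambda$. Summing over $j$ we obtain
$$\prod_{n\geq1}(1+\lambda_n)\sim P_0^{-1}\eee^{\Sigma_\ast}\vartheta(\eee t-\Lambda).$$
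Substituting this into \eqref{eq:hole} proves (a).

(b) Let $k=\lfloor bt\rfloor$. By Theorem \ref{thm:main} and \eqref{eq:v2},
$$-\log\mmp\{Z(t)=k\}=\sum_n\log^+(\lambda_n/\lambda_k)+O(1),$$
and only the terms with $n\leq Ct$ are nonzero. For these $n$, Stirling's formula gives
$$\log(\lambda_n/\lambda_k)=t(\psi(n/t)-\psi(b))+O\big(1+|\log((n+1)/t)|\big).$$
The errors add up to $O(t)$. Since $\psi$ has bounded variation on bounded intervals,
the sum equals $t^2\int_0^\infty(\psi(x)-\psi(b))^+\dd x+O(t)$. Integration by parts
shows that this integral is $|\int_b^{b^\ast}x\log x\,\dd x|$. \qed

\section{Appendix}

We collect the classical facts used above. For a partition $\mu$, let
$s_\mu(w_1,\ldots,w_n)$ be the Schur polynomial. For a series
$h(w)=\sum_{m\geq1}h_mw^m$, let $s_\mu[h]$ and $s_{\mu/\nu}[h]$ be the Schur and skew
Schur functions in which the complete symmetric functions are specialized to the
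Taylor coefficients of $\eee^h$. See \cite[Chapter I]{Macdonald}.

\begin{proposition}\label{prop:schur}
{\rm (a)} Let $\mathsf{m}$ be a finite rotation-invariant measure on $\overline\md$ with
radial moments $\mathsf{m}_j:=\int|w|^{2j}\mathsf{m}(\dd w)$. Let $h$ be analytic in a
neighborhood of $\overline\md$, with $h(0)=0$. Then
$$\frac1{n!}\int|\Delta(w)|^2\prod_{j=1}^n|\eee^{h(w_j)}|^2\,\mathsf{m}(\dd w_j)
=\sum_\mu|s_\mu[h]|^2\prod_{i=1}^n\mathsf{m}_{\mu_i+n-i}
\leq\prod_{j=0}^{n-1}\mathsf{m}_j\cdot\exp\Big(\sum_mm|h_m|^2\Big),$$
where $\mu$ runs over the partitions with at most $n$ parts. The sum of
$|s_\mu[h]|^2$ over all partitions equals $\exp(\sum_mm|h_m|^2)$.

{\rm (b)} For $y\in[0,1)$,
$$\sum_\mu y^{|\mu|}\sum_{\nu\subset\mu}|s_{\mu/\nu}[h]|^2
=\prod_{m\geq1}\frac1{1-y^m}\cdot\exp\Big(\sum_m\frac{my^m}{1-y^m}|h_m|^2\Big).$$
\end{proposition}

\begin{proof}
The functions $\Delta(w)s_\mu(w)=\det(w_j^{\mu_i+n-i})$ are orthogonal, by rotation
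invariance, and
\begin{equation}\label{eq:orth}
\frac1{n!}\int|\Delta(w)s_\mu(w)|^2\prod_j\mathsf{m}(\dd w_j)
=\prod_{i=1}^n\mathsf{m}_{\mu_i+n-i}.
\end{equation}
This is the computation behind Kostlan's theorem. Part (a) follows from Cauchy's
identity $\prod_j\eee^{h(w_j)}=\sum_\mu s_\mu[h]s_\mu(w)$ and from the fact that the
moments do not increase. Part (b) is \cite[Section I.5, Example 28(a)]{Macdonald}; see
also \cite{Borodin}.
\end{proof}

The next formula is due to Szeg\H{o}.

\begin{proposition}\label{prop:szego}
Let $P=\eee^h\in\mathbb{G}_L$ with $h(0)=0$. The Gram determinant of
$1/P,z/P,\ldots,z^{L-1}/P$ in $L^2(\mt)$ equals $\exp(\sum_mm|h_m|^2)$.
\end{proposition}

\begin{proof}
Write $P(z)=\prod_{i\leq L}(1-x_iz)$. By continuity, we may assume that the $x_i$ are
distinct. The functions $1/(1-x_iz)$ are obtained from the given ones by a linear map
with determinant $\pm\Delta(x)$. Their Gram determinant is the Cauchy determinant
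$|\Delta(x)|^2\prod_{i,j}(1-x_i\bar x_j)^{-1}$, and the last product equals
$\exp(\sum_mm|h_m|^2)$.
\end{proof}

\begin{proposition}\label{prop:cohn}
Put $Q_0:=1$ and $Q_j(w):=Q_{j-1}(w)+\alpha_jwQ_{j-1}^\#(w)$, where
$Q_j^\#(w):=w^j\overline{Q_j(1/\bar w)}$. The map
$(\alpha_1,\ldots,\alpha_N)\mapsto Q_N$ is a bijection of $\md^N$ onto $\mathbb{G}_N$,
and $\mathbb{G}_N$ has volume $\pi^N/N!$. If $Q_N$ is uniform on $\mathbb{G}_N$, then
the $\alpha_j$ are independent with densities $(j/\pi)(1-|\alpha|^2)^{j-1}$ on $\md$,
and each $Q_j$ is uniform on $\mathbb{G}_j$.
\end{proposition}

\begin{proof}
Bijectivity is the Schur--Cohn criterion, see \cite[Section 1.7]{Simon}. The leading
coefficient of $Q_j$ is $\alpha_j$. For fixed $\alpha_j$, the other coefficients are
obtained from the coefficients $(x_i)_{1\leq i<j}$ of $Q_{j-1}$ by the real-linear map
$x_i\mapsto x_i+\alpha_j\bar x_{j-i}$. Its determinant is $(1-|\alpha_j|^2)^{j-1}$,
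and the remaining claims follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIK} G. Alsmeyer, A. Iksanov and Z. Kabluchko, On decoupled standard random
walks. J. Theoret. Probab. 38 (2025).

\bibitem{Borodin} A. Borodin, Periodic Schur process and cylindric partitions. Duke
Math. J. 140 (2007), 391--468.

\bibitem{BIM} D. Buraczewski, A. Iksanov and A. Marynych, On local large deviations
for decoupled random walks. Preprint, arXiv (2025).

\bibitem{Charlier} C. Charlier, Large gap asymptotics on annuli in the random normal
matrix model. Math. Ann. 388 (2024), 3529--3587.

\bibitem{CV} S.-J. Chern and J. D. Vaaler, The distribution of values of Mahler's
measure. J. Reine Angew. Math. 540 (2001), 1--47.

\bibitem{Du} Y.-H. Du, Hole phenomenon of Gaussian analytic functions with
power-exponential weights. Preprint, arXiv:2602.24193 (2026).

\bibitem{Forrester} P. J. Forrester, Some statistical properties of the eigenvalues of
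complex random matrices. Phys. Lett. A 169 (1992), 21--24.

\bibitem{GN} S. Ghosh and A. Nishry, Gaussian complex zeros on the hole event: the
emergence of a forbidden region. Comm. Pure Appl. Math. 72 (2019), 3--62.

\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, Zeros of Gaussian
analytic functions and determinantal point processes. Amer. Math. Soc., 2009.

\bibitem{KK} R. Killip and R. Kozhan, Matrix models and eigenvalue statistics for
truncations of classical ensembles of random unitary matrices. Comm. Math. Phys. 349
(2017), 991--1027.

\bibitem{Kostlan} E. Kostlan, On the spectra of Gaussian matrices. Linear Algebra
Appl. 162--164 (1992), 385--388.

\bibitem{Krishnapur06} M. Krishnapur, Overcrowding estimates for zeroes of planar and
hyperbolic Gaussian analytic functions. J. Stat. Phys. 124 (2006), 1399--1423.

\bibitem{Krishnapur09} M. Krishnapur, From random matrices to random analytic
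functions. Ann. Probab. 37 (2009), 314--346.

\bibitem{Macdonald} I. G. Macdonald, Symmetric functions and Hall polynomials, 2nd ed.
Oxford Univ. Press, 1995.

\bibitem{NSV} F. Nazarov, M. Sodin and A. Volberg, The Jancovici--Lebowitz--Manificat
law for large fluctuations of random complex zeroes. Comm. Math. Phys. 284 (2008),
833--865.

\bibitem{Nishry} A. Nishry, Asymptotics of the hole probability for zeros of random
entire functions. Int. Math. Res. Not. (2010), 2925--2946.

\bibitem{DLMF} F. W. J. Olver et al. (eds.), NIST handbook of mathematical functions.
Cambridge Univ. Press, 2010.

\bibitem{PV} Y. Peres and B. Vir\'ag, Zeros of the i.i.d.\ Gaussian power series: a
conformally invariant determinantal process. Acta Math. 194 (2005), 1--35.

\bibitem{Shirai} T. Shirai, Large deviations for the fermion point process associated
with the exponential kernel. J. Stat. Phys. 123 (2006), 615--629.

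\bibitem{Simon} B. Simon, Orthogonal polynomials on the unit circle, Part 1. Amer.
Math. Soc., 2005.

\bibitem{ST} M. Sodin and B. Tsirelson, Random complex zeroes, III. Decay of the hole
probability. Israel J. Math. 147 (2005), 371--379.

\bibitem{ZZ} O. Zeitouni and S. Zelditch, Large deviations of empirical measures of
zeros of random polynomials. Int. Math. Res. Not. (2010), 3935--3992.

\end{thebibliography}

\end{document}
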